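# Concentration and cutoff for Markov chains by entropy methods

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every stationary, strongly mixing Markov chain on a Polish space is isomorphic to an i.i.d. sequence. Neither a rate of mixing nor irreducibility is assumed. Consequently, if sums of bounded functions of a chain concentrate uniformly, then so do all Lipschitz functions of its trajectory. We then show that the spectral gap gives no quantitative control of these fluctuations: there is no spectral transportation cost inequality. Finally, we construct Cayley graphs of bounded degree whose relaxation time is negligible compared to their mixing time, but which have no cutoff, and not even a pre-cutoff. Thus Peres's product condition does not imply cutoff for simple random walks on transitive graphs of bounded degree.

Both main proofs use the fact that entropy can drop substantially only at a few steps. We combine this with a decomposition theorem of Tim Austin in the first proof, and with the expanders of Martin Kassabov in the second.

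*AMS subject classifications:* 60J05, 60J10, 60E15, 37A35.

*Keywords:* concentration inequalities, Markov chain, spectral gap, mixing time, Bernoulli shift, cutoff.

## 1. Introduction

Let $X_1,\dots,X_n$ be consecutive states of a stationary Markov chain, and let $f$ be a function that changes by at most 1 when one coordinate is changed. For independent variables, McDiarmid's inequality says that $f(X_1,\dots,X_n)$ fluctuates by $O(\sqrt n)$.

For Markov chains, Paulin (2015) obtained two kinds of bounds. Sums fluctuate by $O(\sqrt{n/\gamma_{\rm ps}})$, where $\gamma_{\rm ps}$ is the pseudo spectral gap. General functions fluctuate by $O(\sqrt{n\,t_{\rm mix}})$, where $t_{\rm mix}$ is the mixing time. The second bound can be much weaker, since many chains on general state spaces have a spectral gap but never converge in total variation.

This leaves a basic question: does the behaviour of sums, and in particular the spectral gap, control general functions of the trajectory? The "spectral transportation cost inequality" conjecture of Kontorovich (2007, Section 6.4), which motivated Paulin's work, is one form of this question. The cutoff problem is another. It asks whether convergence to equilibrium happens at a sharply defined time whenever the relaxation time is much smaller than the mixing time.

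We show that the answer is positive qualitatively, and negative quantitatively.

* If sums concentrate uniformly, at any rate, then the chain is isomorphic to an i.i.d. sequence. All Lipschitz functions then satisfy an exponential tail bound outside a single event of small probability (Theorem 2.4 and Corollary 2.5).
* The mixing time in McDiarmid's inequality cannot be replaced by any function of the spectral gap (Theorem 3.1).
* The product condition does not imply cutoff, even for simple random walks on Cayley graphs of bounded degree (Theorem 3.2).

Section 1.1 fixes the notation. Section 2 states the positive results with applications, and Section 3 states the negative ones. Earlier work is discussed in Section 4, and the proofs are in Section 5.

### 1.1. Basic definitions

Throughout, $X=(X_t)_{t\in\mathbb Z}$ is a stationary Markov chain on a Polish space $\Omega$, with kernel $P$ and stationary distribution $\pi$. We do not assume $\phi$-irreducibility. Let
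$$d(t):=\sup_x d_{\rm TV}(P^t(x,\cdot),\pi),\qquad t_{\rm mix}(\epsilon):=\min\{t:d(t)\le\epsilon\},\qquad t_{\rm mix}:=t_{\rm mix}(1/4).$$
Non-integer times are rounded down.

For a reversible chain, the absolute spectral gap $\gamma^*$ is one minus the norm of $P$ on the mean zero functions in $L^2(\pi)$. The relaxation time is $t_{\rm rel}:=1/\gamma^*$. For a general chain, $\gamma_{\rm ps}>0$ means that some power of $P$ has norm less than 1 on these functions.

We write $\mathcal L$ for the law of a random variable, $H$ for Shannon entropy, and $D(p\|q)$ for relative entropy. For distributions on a finite set, with $\|\cdot\|$ the Euclidean norm, we have the standard bounds
$$d_{\rm TV}(p,q)^2\le\|\sqrt p-\sqrt q\|^2\le D(p\|q).\tag{1.1}$$
Conversely, if $p\le Kq$ with $K\ge2$, then
$$D(p\|q)\le C\log K\,\|\sqrt p-\sqrt q\|^2,\tag{1.2}$$
because $x\log x-x+1\le C\log K\,(\sqrt x-1)^2$ on $[0,K]$. The letters $c$ and $C$ denote positive absolute constants, which may change from line to line.

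## 2. Strongly mixing chains

### 2.1. Preliminaries

**Definition 2.1 (Strong mixing).** Let
$$\alpha(n):=\sup_{A,B}|\mathbb P(X_0\in A,X_n\in B)-\pi(A)\pi(B)|.$$
The chain is *strongly mixing* if $\alpha(n)\to0$.

Every chain with $\gamma_{\rm ps}>0$ is strongly mixing. The following elementary fact identifies strong mixing with uniform concentration of sums.

**Proposition 2.2.** *The chain is strongly mixing if and only if*
$$\sup_{|f_1|,\dots,|f_n|\le1}\operatorname{Var}\big[f_1(X_1)+\dots+f_n(X_n)\big]=o(n^2).$$

**Definition 2.3 (Bernoulli property).** A stationary process is *Bernoulli* if it is the image of a two-sided i.i.d. sequence under a measurable, almost everywhere invertible map that commutes with the shift. Infinite entropy is allowed.

For a separable metric space $(E,\varrho)$ of diameter at most 1, let $\mathrm{Lip}_n$ be the set of functions $f:E^n\to\mathbb R$ such that
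$$|f(y)-f(y')|\le\sum_{i=1}^n\varrho(y_i,y_i').$$
When $E$ is countable and $\varrho$ is the discrete metric, this is the bounded differences condition.

### 2.2. Results

**Theorem 2.4 (Strongly mixing chains are Bernoulli).** *Every stationary, strongly mixing Markov chain on a Polish space is Bernoulli.*

**Corollary 2.5 (From sums to Lipschitz functions).** *Suppose that $X$ is strongly mixing. Let $\varphi:\Omega\to E$ be measurable, and put $Y:=(\varphi(X_1),\dots,\varphi(X_n))$. For every $t>0$, there are $\kappa>0$ and events $\mathcal E_n$ with $\mathbb P(\mathcal E_n)\to1$ such that*
$$\mathbb P\big(\{|f(Y)-\mathbb Ef(Y)|\ge tn\}\cap\mathcal E_n\big)\le2e^{-\kappa n}$$
*for every $n$ and every $f\in\mathrm{Lip}_n$. In particular,*
$$\sup_{f\in\mathrm{Lip}_n}\operatorname{Var}f(Y)=o(n^2).\tag{2.1}$$

**Remark 2.6.** An ergodic aperiodic chain is strongly mixing as soon as $\alpha(n)<1/4$ for one $n$ (Bradley 2005, Theorem 3.4). Hence such a chain is either Bernoulli, or $\alpha(n)$ takes its largest possible value $1/4$ for every $n$.

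### 2.3. Applications

**Example 2.7 (Continuous time).** Consider a stationary, strongly mixing Markov process with càdlàg paths. Its path segments over the intervals $[t,t+1]$, $t\in\mathbb Z$, form a strongly mixing Markov chain. Thus its time-one shift is Bernoulli. No transition density is needed, so this covers infinite-dimensional processes.

**Example 2.8 (Random walks on group actions).** Let a group with a finite symmetric generating set $\Sigma$ act on $(\Omega,\pi)$, preserving $\pi$. Suppose that the action is *strongly ergodic*: for every $\epsilon>0$ there is $K$ such that, for all measurable $A$,
$$\pi(A)(1-\pi(A))\le\epsilon+K\sum_{s\in\Sigma}\pi(sA\,\triangle\,A).\tag{2.2}$$
Let $X_t=s_tX_{t-1}$, where the $s_t$ are i.i.d., equal to the identity with probability $1/2$ and otherwise uniform on $\Sigma$. Then the skew product process $(s_t,X_t)$ is Bernoulli.

To see this, put $u=P^n1_B$. Since $0\le P\le I$, the spectral theorem gives $\langle u,(I-P)u\rangle\le1/(2n+1)$. Integrating (2.2) over the level sets of $u$ gives
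$$\tfrac12\|u-\pi(u)\|_1\le\epsilon+K\sum_s\|u\circ s-u\|_1.$$
The last sum tends to zero uniformly in $B$. So $X$ is strongly mixing, and therefore so is the chain $(s_t,X_t)$.

Strongly ergodic actions need not have a spectral gap (Schmidt 1981), and without one, $\alpha(n)$ does not decay exponentially. Moreover, if $\pi$ has no atoms, then $d_{\rm TV}(P^t(x,\cdot),\pi)=1$ for all $x$ and $t$.

## 3. Limits of spectral methods

### 3.1. Preliminaries

Let $\Omega$ be finite, and let $\mu$ be the law of $(X_1,\dots,X_n)$. Marton's transportation cost inequality with constant $K$ states that
$$W_1(\nu,\mu)\le\sqrt{Kn\,D(\nu\|\mu)}\quad\text{for every }\nu,\tag{3.1}$$
where $W_1$ is the transportation distance for the Hamming metric. Taking $\nu=(1+\epsilon(f-\mu(f)))\mu$ and letting $\epsilon\to0$, we see that (3.1) implies $\operatorname{Var}_\mu f\le Kn/2$ for $f\in\mathrm{Lip}_n$.

By Paulin (2015) and Bobkov–Götze duality, (3.1) holds with $K=Ct_{\rm mix}$. A spectral version would have $K$ depend only on the spectral gap.

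A sequence of chains has *cutoff* if $t_{\rm mix}(\epsilon)/t_{\rm mix}(1-\epsilon)\to1$ for every $0<\epsilon<1/2$. It has *pre-cutoff* if the upper limit of this ratio is bounded uniformly in $\epsilon$. For reversible chains, both properties require the *product condition* $t_{\rm rel}=o(t_{\rm mix})$. Peres proposed in 2004 that this condition should also be sufficient for natural families of chains; see Chen and Saloff-Coste (2008) and Levin and Peres (2017, Chapter 18).

### 3.2. Results

**Theorem 3.1 (No spectral transportation cost inequality).**

(i) *There are finite reversible chains with $\gamma^*\ge1/2$, arbitrarily large integers $n\ge c\,t_{\rm mix}$, and functions $f\in\mathrm{Lip}_n$ for the discrete metric, such that*
$$\operatorname{Var}f(X_1,\dots,X_n)\ge n^2/200.$$
*For these chains, (3.1) requires $K\ge n/100\ge c\,t_{\rm mix}$.*

(ii) *For every sequence $\epsilon_n\to0$, there is a reversible chain on a compact metric space, with $\gamma^*\ge1/2$, such that*
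$$\sup_{f\in\mathrm{Lip}_n}\operatorname{Var}f(X_1,\dots,X_n)\ge\epsilon_nn^2\quad\text{for infinitely many }n.$$

Thus (2.1) is best possible, even in the presence of a spectral gap.

**Theorem 3.2 (The product condition does not imply cutoff).** *There are an integer $\Delta$ and a sequence of $\Delta$-regular Cayley graphs of symmetric groups whose lazy simple random walks satisfy $t_{\rm rel}=o(t_{\rm mix})$, but*
$$\liminf d(s\,t_{\rm mix})>0\quad\text{for every }s<\infty.$$
*In particular, these walks have neither cutoff nor pre-cutoff.*

**Remark 3.3.** Our graphs have $t_{\rm rel}\to\infty$. The theorem does not decide the conjecture that transitive expanders have cutoff.

## 4. Comparison with earlier results

Marton (1996) proved (3.1) for contracting chains, and Paulin (2015) obtained constants proportional to the mixing time. For $\phi$-irreducible aperiodic chains, Dedecker and Gouëzel (2015) showed that McDiarmid's inequality with some constant is equivalent to geometric ergodicity. These results rest on convergence in total variation, which Corollary 2.5 does not need. The connection between concentration and the Bernoulli property was developed by Marton and Shields (1994).

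Friedman and Ornstein (1970) proved that finite mixing Markov chains, and more generally finite-valued absolutely regular processes, are Bernoulli. Ornstein and Shields (1973) treated chains with transition densities. Ornstein asked whether strong mixing is enough for a finite-valued stationary process (Bradley 2005, Question 4), and Martin (1974) proved this under a superexponential rate. Since factors of Bernoulli processes are Bernoulli, Theorem 2.4 gives a positive answer, with no rate, for all functions of strongly mixing Markov chains.

Some uniformity in the mixing assumption is needed: Kalikow's (1982) non-Bernoulli K-automorphism comes from a Markov chain. For diffeomorphisms preserving a smooth measure, Dolgopyat, Kanigowski and Rodriguez Hertz (2024) derived the Bernoulli property from exponential mixing, by equidistribution over exponentially many cells. In our proof the cells are supplied by Austin (2018), and the Markov property replaces the rate.

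Decrement arguments for entropy are well known, see for example Tao (2016). Square roots of densities were used to connect entropy with spectral estimates by Ozawa (2020), among others. The covariance inequality (5.1) goes back to Dehling and Philipp (1982).

The product condition implies cutoff for lazy birth-and-death chains (Ding, Lubetzky and Peres 2010) and for lazy walks on trees (Basu, Hermon and Peres 2017). The classical counterexamples are due to Aldous and Pak, see Levin and Peres (2017). Aldous's example is not transitive, and neither are the expanders without cutoff of Lubetzky and Sly (2011). Pak's example can be made transitive, but it uses rare jumps to equilibrium, and so has unbounded degree. We know of no earlier counterexample that is both transitive and of bounded degree.

Our construction starts from the lamplighter walk on a cycle, whose mixing is governed by a cover time (Peres and Revelle 2004). That walk has no cutoff, but it also fails the product condition. The new point is to remove its slow eigenfunctions while keeping the influence of the cover time. Splitting the entropy of a shuffle card by card is in the spirit of Morris (2009).

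## 5. Proofs

### 5.1. Proofs for strongly mixing chains

**Proof of Proposition 2.2.** If $|f_i|,|f_j|\le1$, then $|\operatorname{Cov}(f_i(X_i),f_j(X_j))|\le4\alpha(|i-j|)$. This gives one direction.

For the other, fix $A$ and $B$, and let $M_i:=P^{n-i}1_B(X_i)-\pi(B)$ for $0\le i\le n$. This is a centred martingale, so
$$\operatorname{Cov}(M_i,M_j)\ge\mathbb EM_0^2\ge\big(\mathbb E[1_A(X_0)M_0]\big)^2.$$
The supremum in the proposition is therefore at least $n^2\alpha(n)^2$. ∎

The next lemma is the only place where the proof of Theorem 2.4 uses the Markov property. It upgrades mixing for single events to mixing for exponentially many events at once. Let $\mathcal F_t:=\sigma(X_u:u\le t)$.

**Lemma 5.1.** *Let $S$ be a function of $(X_t)_{t\ge n}$ taking at most $r$ values. For $1\le g\le n$,*
$$\mathbb E\,d_{\rm TV}\big(\mathcal L(S\mid\mathcal F_0),\mathcal L(S)\big)\le\left(\frac{2\log r}{\lfloor n/g\rfloor}+32\,\alpha(g)\right)^{1/2}.$$

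*Proof.* Suppose that $u$ is a function of $X_{t+g}$ and $v$ is a function of $X_t$, both with values in the unit ball of $\mathbb R^r$. Then
$$|\mathbb E\langle u,v\rangle-\langle\mathbb Eu,\mathbb Ev\rangle|\le8\alpha(g).\tag{5.1}$$
Indeed, for $r=1$ the bound holds with $4\alpha(g)$. By Grothendieck's inequality, replacing scalars in $[-1,1]$ by vectors of norm at most 1 increases the supremum of a real bilinear form by a factor less than 2. This proves (5.1) for simple functions, and the general case follows by approximation.

Let $K:=\lfloor n/g\rfloor$, and let $q_i:=\mathcal L(S\mid\mathcal F_{ig})$ for $0\le i\le K$. By the Markov property, $q_i$ is a function of $X_{ig}$. Moreover,
$$\sum_{i=1}^K\mathbb ED(q_i\|q_{i-1})=H(S\mid\mathcal F_0)-H(S\mid\mathcal F_{Kg})\le\log r.$$
Choose $i$ whose term is at most $(\log r)/K$. Put $u:=\sqrt{q_i}$ and $v:=\sqrt{q_{i-1}}$, which are unit vectors. By (1.1), $\mathbb E\langle u,v\rangle\ge1-(\log r)/(2K)$. So (5.1) gives
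$$\|\mathbb Ev\|\ge1-\frac{\log r}{2K}-8\alpha(g).$$
Let $v'$ be an independent copy of $v$. Since $\mathcal L(S)=\mathbb Eq_{i-1}$, convexity and (1.1) give
$$\big(\mathbb E\,d_{\rm TV}(q_{i-1},\mathcal L(S))\big)^2\le\mathbb E\|v-v'\|^2=2(1-\|\mathbb Ev\|^2)\le4(1-\|\mathbb Ev\|).$$
Finally, $q_0=\mathbb E[q_{i-1}\mid\mathcal F_0]$, so the same bound holds for $q_0$. ∎

Let $\bar d$ denote the transportation distance for the normalised Hamming metric. We use two published results.

**Ornstein's criterion** (Ornstein 1974). *A finite-valued stationary process $Y$ is Bernoulli if it is very weak Bernoulli, that is, if for every $\epsilon>0$ there is $n$ such that*
$$\mathbb E\,\bar d\big(\mathcal L(Y_1,\dots,Y_n\mid Y_t,\ t\le0),\ \mathcal L(Y_1,\dots,Y_n)\big)\le\epsilon.$$
*Moreover, a system generated by an increasing sequence of Bernoulli factors is Bernoulli.*

**Austin's decomposition** (Austin 2018, Theorem C). *For every $\epsilon>0$ there are $b,\kappa>0$ such that the following holds for every finite alphabet $\mathcal B$ and all sufficiently large $N$. Let $\mu$ be a law on $\mathcal B^N$ with marginals $\mu^{(i)}$. There is a partition $U_1,\dots,U_r$ of $\mathcal B^N$ such that*

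(a) $\log r\le\log b+b\big(\sum_iH(\mu^{(i)})-H(\mu)\big)$;

(b) $\mu(U_1)<\epsilon$;

(c) *for $j\ge2$, we have $\mu(U_j)>0$, and every law $\nu$ satisfies*
$$\bar d\big(\nu,\mu(\cdot\mid U_j)\big)\le\frac{D(\nu\|\mu(\cdot\mid U_j))}{\kappa N}+\epsilon.$$

It is essential that $b$ does not depend on the alphabet.

**Proof of Theorem 2.4.** The Borel sets of $\Omega$ are generated by an increasing sequence of finite partitions. It is therefore enough to show that $Y_t:=\varphi(X_t)$ is very weak Bernoulli whenever $\varphi$ takes values in a finite set $\mathcal A$. Let $H_T:=H(Y_1,\dots,Y_T)$, and let $h:=\lim H_T/T=\inf H_T/T$.

Fix $\epsilon>0$, and take $b$ and $\kappa$ from Austin's decomposition. Choose $g$ such that $32\alpha(g)\le\epsilon^2/2$. Then choose $\ell$ such that
$$H_\ell/\ell-h\le\frac{\epsilon^3}{16gb}.$$
Let $N\to\infty$, and put $T:=N\ell$ and $n:=\lceil\epsilon T\rceil$.

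Regard $\xi:=(Y_{n+1},\dots,Y_{n+T})$ as a word of length $N$ over the alphabet $\mathcal A^\ell$, and let $\mu$ be its law. Decompose $\mu$ as above, and let $S$ be the index of the cell containing $\xi$. Since $H_T\ge Th$, part (a) gives
$$\log r\le\log b+bT(H_\ell/\ell-h)\le\log b+\frac{\epsilon^3T}{16g}.$$
For large $N$, the bound in Lemma 5.1 is therefore at most $\epsilon$.

Let $\mu_\omega$ be the conditional law of $\xi$ given $(Y_t)_{t\le0}$. Put $p_j:=\mu(U_j)$ and $p_j(\omega):=\mu_\omega(U_j)$. By Lemma 5.1 and convexity,
$$\mathbb E\,d_{\rm TV}(p(\omega),p)\le\epsilon.$$
We compare $\mu_\omega$ with $\mu$ inside each cell, and then correct the weights of the cells. This gives
$$\begin{aligned}
\bar d(\mu_\omega,\mu)&\le d_{\rm TV}(p(\omega),p)+\sum_jp_j(\omega)\,\bar d\big(\mu_\omega(\cdot\mid U_j),\mu(\cdot\mid U_j)\big)\\
&\le d_{\rm TV}(p(\omega),p)+p_1(\omega)+\epsilon+\frac{D(\mu_\omega\|\mu)}{\kappa N}.
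\end{aligned}$$
The second line uses (c) and the chain rule for relative entropy. Also,
$$\mathbb ED(\mu_\omega\|\mu)=H_T-H(\xi\mid Y_t,\ t\le0)\le H_T-H(\xi\mid Y_t,\ t\le n)=H_T-Th.$$
This is $o(N)$, because $\ell$ is fixed. Hence $\mathbb E\bar d(\mu_\omega,\mu)\le3\epsilon+o(1)$.

The normalised Hamming distance on $\mathcal A^T$ is at most the one on $(\mathcal A^\ell)^N$. Restoring the coordinates $Y_1,\dots,Y_n$ costs at most $n/(n+T)\le\epsilon+o(1)$. For large $N$, the very weak Bernoulli condition thus holds at length $n+T$ with error $5\epsilon$. ∎

**Proof of Corollary 2.5.** By Theorem 2.4, we can write $Y_i=\Phi((\xi_{i+j})_{j\in\mathbb Z})$ with $(\xi_j)$ i.i.d. Since $E$ is separable, there are an integer $w$ and a function $\tilde Y_0$ of $\xi_{-w},\dots,\xi_w$ such that $\mathbb E\varrho(Y_0,\tilde Y_0)\le t/4$. Define $\tilde Y_i$ by shifting, and let
$$\mathcal E_n:=\Big\{\sum_{i=1}^n\varrho(Y_i,\tilde Y_i)\le tn/2\Big\}.$$
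The ergodic theorem gives $\mathbb P(\mathcal E_n)\to1$.

On $\mathcal E_n$, a deviation of $f(Y)$ from its mean by $tn$ forces a deviation of $f(\tilde Y)$ from its mean by $tn/4$. The latter is a function of $n+2w$ independent variables, with differences at most $2w+1$. McDiarmid's inequality gives the claim with $\kappa=t^2/(8(2w+1)^3)$. Since the oscillation of $f$ is at most $n$, (2.1) follows. ∎

### 5.2. Proof of Theorem 3.1

Lubotzky, Phillips and Sarnak (1988) constructed arbitrarily large 18-regular graphs with the following properties. If $N$ is the number of vertices, then the girth is of order $\log N$, and all adjacency eigenvalues except the top one have absolute value at most $2\sqrt{17}$. Simple random walk on such a graph has $\gamma^*\ge1-\sqrt{17}/9>1/2$, and hence $t_{\rm mix}\le C\log N$.

Let $n$ be the largest multiple of 4 such that $2n$ is less than the girth. Then $n$ is of order $\log N$, so $n\ge c\,t_{\rm mix}$.

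A walk $x=(x_1,\dots,x_n)$ stays in a tree rooted at $x_1$. Call the walk *good* if $x_t$ has depth at least $n/2$ for all $t>3n/4$. Each step increases the depth with probability at least $17/18$, so the walk is good with probability $1-o(1)$.

For a good walk, the vertices $x_t$ with $t>3n/4$ all have the same ancestors at depths $n/4+1,\dots,n/2$. Let $\mathcal S(x)$ be the set of these $n/4$ ancestors. If $s\le n/4$ and $t>3n/4$, then the tree path from $x_s$ to $x_t$ contains $\mathcal S(x)$. By the girth condition, it is the only path of length less than $n$ between these vertices. Consequently,
$$\text{every walk }x'\text{ with }x'_s=x_s\text{ and }x'_t=x_t\text{ visits all of }\mathcal S(x).\tag{5.2}$$

Mark each vertex independently with probability $1/n$. Let $F_1$ be the set of good walks for which $\mathcal S(x)$ contains a marked vertex. Let $F_2$ be the set of walks that visit no marked vertex. Two independent stationary walks are disjoint with probability at least $1-n^2/N$. So the average of $\mu(F_1)\mu(F_2)$ over the markings is at least
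$$(1-e^{-1/4})e^{-1}-o(1)>0.08.$$
Fix a marking with $\mu(F_1)\mu(F_2)\ge0.08$. By (5.2), the Hamming distance between $F_1$ and $F_2$ is at least $n/4$. The distance $f$ to $F_1$ therefore satisfies
$$\operatorname{Var}f\ge\mu(F_1)\mu(F_2)(n/4)^2\ge n^2/200.$$
This proves (i).

For (ii), choose examples from (i) with lengths $n_j\to\infty$ and functions $f_j$, such that $\epsilon_{n_j}\le4^{-j}/200$ for $j\ge1$. Run all these chains simultaneously and independently. The resulting chain is reversible and has $\gamma^*\ge1/2$. Give its state space the metric $\sum_j2^{-j}1[x^{(j)}\ne y^{(j)}]$. Then $2^{-j}f_j$, evaluated on the $j$th component, lies in $\mathrm{Lip}_{n_j}$ and has variance at least $\epsilon_{n_j}n_j^2$. ∎

### 5.3. Proof of Theorem 3.2

We use two facts about symmetric groups.

**Kassabov's theorem** (Kassabov 2007). *For every finite set $A$, the group $\mathrm{Sym}(A)$ has a symmetric generating set $\Sigma_A$, of size at most $C$, whose Cayley graph has spectral gap at least $c$.*

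**Subadditivity of entropy.** *Let $g$ be a random permutation with law $\mu$, and let $\mu^x$ be the law of $g^{-1}(x)$. Then*
$$\sum_xD(\mu^x\|\text{uniform})\le2D(\mu\|\text{uniform}).\tag{5.3}$$

This is the entropy form of an inequality of Carlen, Lieb and Loss (2006): for a uniform permutation, $\mathbb E\prod_xf_x(g^{-1}(x))\le\prod_x\|f_x\|_2$, with norms taken in the uniform probability measure. To get (5.3), let $f_x$ be the square root of the density of $\mu^x$, and apply the variational formula for relative entropy.

**The graphs.** Let $k\to\infty$, and put
$$L:=2^{k^3},\qquad m:=2kL,\qquad M:=\lceil m^{3/2}\rceil,\qquad N:=M+2m.$$
There are $N$ positions. They consist of a *ring* $\mathbb Z_m\times\{0,1\}$ and a *reservoir* $\mathcal R$ of size $M$. The position $(i,a)$ is in *column* $i$ and *layer* $a$.

The *doors* are the position $(0,0)$ and the $k$ positions $(2Lj,1)$, $0\le j<k$. Let $A$ be the union of $\mathcal R$ and the doors. Let $G$ be the symmetric group on all positions, and define two elements of $G$.

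* The rotation $y$ sends $(i,a)$ to $(i+1,a)$ and fixes $\mathcal R$.
* The flip $\sigma$ exchanges the two layers in every column $i\equiv L\pmod{2L}$, and fixes everything else.

Our generating set is $\Sigma:=\Sigma_A\cup\{y,y^{-1},\sigma\}$, where $\Sigma_A$ does not contain the identity. Passing to a subsequence, we may assume that $|\Sigma|=\Delta$ is constant.

Let $g_t=s_t\cdots s_1$ be the lazy walk. We view it as a shuffle, with card $x$ at position $g_t(x)$. Steps in $\{y,y^{-1},\sigma\}$ are called *ring steps*. The others, including the identity, are called *reservoir steps*. Let $R_t\in\mathbb Z$ be the net rotation by time $t$. It moves up or down by one with probability $1/(2\Delta)$ each.

The mechanism is as follows. Cards meet doors on the time scale $L^2$, which bounds the relaxation time. However, a card can pass a door in the other layer, except in column 0. Some cards therefore keep moving rigidly with the ring until column 0 catches them. This takes a time of order $m^2$ that is not concentrated.

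**Lemma 5.2.** *The set $\Sigma$ generates $G$, and $t_{\rm rel}\le CL^2$.*

*Proof.* We claim that every $g\in G$ is a product of at most $CL$ elements of $\mathrm{Sym}(A)\cup\{y,y^{-1},\sigma\}$.

During $2L$ successive rotations, every position of layer 1 is carried to a door exactly once. Insert an element of $\mathrm{Sym}(A)$ after each rotation, and finish with $y^{-2L}$. In this way we can fill layer 1 with any $m$ prescribed cards from the reservoir, in any order, without changing layer 0. Also, $y^{-2L}(\sigma y)^{2L}$ exchanges the two layers. So $CL$ factors suffice to fill the whole ring with any $2m$ prescribed cards from the reservoir.

Since $M\ge4m$, we can first fill the ring with cards whose destination under $g$ is in $\mathcal R$. All cards destined for the ring are then in the reservoir, and we load them into their places. An element of $\mathrm{Sym}(\mathcal R)$ completes $g$, which proves the claim.

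For $f:G\to\mathbb R$, put $\delta:=\max_{s\in\Sigma}\|f(s\,\cdot)-f\|_2$. Kassabov's theorem, applied on each coset of $\mathrm{Sym}(A)$, gives $\|f(h\,\cdot)-f\|_2\le C\delta$ for every $h\in\mathrm{Sym}(A)$. By the claim, $\|f(g\,\cdot)-f\|_2\le CL\delta$ for every $g\in G$. Averaging the square over $g$ gives $\operatorname{Var}f\le CL^2\delta^2$. Since the degree is bounded and the walk is lazy, the lemma follows. ∎

**Lemma 5.3.** *Let $B$ be a standard Brownian motion. For every $s>0$,*
$$\liminf_{k\to\infty}d(sm^2)\ge\mathbb P\Big(\max_{v\le s/\Delta}|B_v|<1/8\Big).$$

*Proof.* Let $F$ be the set of permutations that move at least three of the cards $(i,0)$ to the ring, all with the same displacement of column. Its uniform measure is at most
$$m\cdot m^3\big(2/(N-2)\big)^3=o(1).$$
It remains to bound $\mathbb P(g_T\in F)$ from below, where $T:=\lfloor sm^2\rfloor$.

Let $\tau_0:=0$, and let $\tau_{j+1}$ be the first time after $\tau_j$ with $|R_t-R_{\tau_j}|=L/2$. Let $J$ be the number of $j\ge1$ with $\tau_j\le T$. Orthogonality of martingale increments gives $(L/2)^2\,\mathbb EJ\le T$. So $\mathbb EJ\le16sk^2$, and $\mathbb P(J>k^{5/2})\to0$.

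Condition on a rotation path with $J\le k^{5/2}$ and $\max_{t\le T}|R_t|<m/8$. Each remaining step then equals $\sigma$ independently, with probability at most $1/2$.

Consider a card starting at $(i,0)$, where $m/2<i<m/2+L$. Until it meets a door, it is in column $i+R_t$, which is never column 0. Cut time into periods ending at the successive times when $i+R_t\equiv0\pmod{2L}$. The card avoids all doors up to time $T$ if its column is flipped an even number of times in each completed period.

A flip is possible in a completed period only if $R$ moves by at least $L$ within it. Such a period contains one of $\tau_1,\dots,\tau_J$. A binomial variable with success probability at most $1/2$ is even with probability at least $1/2$. Thus the card avoids all doors with conditional probability at least $2^{-J}$.

Our $L-1$ values of $i$ are distinct modulo $2L$. The corresponding events depend on disjoint sets of steps, and so are conditionally independent. Since $(L-1)2^{-k^{5/2}}\to\infty$, at least three of these cards avoid the doors with probability $1-o(1)$. In that case $g_T\in F$. Donsker's theorem completes the proof. ∎

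We now turn to the upper bound on the mixing time. Allow $g_0$ to have any law $\mu_0$. Let $\mathcal G_t$ record which of the first $t$ steps are ring steps, together with their values. Let $\mu_t$ be the conditional law of $g_t$ given $\mathcal G_t$, which is also its law given $\mathcal G_\infty$.

For a set $I$ of positions, let $\Pi_I$ denote averaging over left multiplication by $\mathrm{Sym}(I)$. Put
$$D_t:=D(\mu_t\|\text{uniform}),\qquad V_t:=\|\sqrt{\mu_t}-\Pi_A\sqrt{\mu_t}\|^2.$$

**Lemma 5.4.** *The sequence $D_t$ is non-increasing, and $\sum_{t\ge0}\mathbb EV_t\le CD_0$. Moreover, for $I\subset A$,*
$$\|\sqrt{\mu_t}-\sqrt{\Pi_I\mu_t}\|^2\le2V_t.\tag{5.4}$$

*Proof.* A ring step translates $\mu_t$, so it does not change $D_t$. A reservoir step has probability at least $1/2$. It gives $\mu_{t+1}=\sum_s\nu(s)\,s\mu_t$, where $s\mu_t$ is the left translate, and $\nu$ gives mass at least $c$ to the identity and to each element of $\Sigma_A$. In this case, (1.1) and the triangle inequality give
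$$\begin{aligned}
D_t-D_{t+1}&=\sum_s\nu(s)D(s\mu_t\|\mu_{t+1})\ge\sum_s\nu(s)\|\sqrt{s\mu_t}-\sqrt{\mu_{t+1}}\|^2\\
&\ge c\sum_{s\in\Sigma_A}\|\sqrt{s\mu_t}-\sqrt{\mu_t}\|^2\ge cV_t.
\end{aligned}$$
The last step is Kassabov's theorem. Taking expectations and summing proves the first claim.

On a coset of $\mathrm{Sym}(I)$, let $a$ and $b$ be the mean and the root mean square of $\sqrt{\mu_t}$. Its mean square distance from $b$ is $2b(b-a)\le2(b^2-a^2)$. So the left side of (5.4) is at most $2\|\sqrt{\mu_t}-\Pi_I\sqrt{\mu_t}\|^2\le2V_t$. ∎

The next lemma shows that one sweep of the ring reduces the relative entropy by a power of $m$.

**Lemma 5.5.** *Let $T\ge m^2$, and let $\zeta$ be independent of the walk, with $\mathbb P(\zeta=t)=T^{-1}(1-1/T)^t$ for $t\ge0$. Let $\mathcal C$ be the event that $R_0,\dots,R_\zeta$ cover all residues modulo $m$. For large $k$, and every $\mu_0$,*
$$\mathbb E[D_\zeta1_{\mathcal C}]\le m^{-2/5}D_0.$$

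*Proof.* Place a *slot* at each position of the ring, and let the slots move with the ring steps only. The card in a slot can change only while that slot is at a door.

Condition on $\mathcal G_\infty$ and $\zeta$, and suppose that $\mathcal C$ occurs. Every slot visits column 0, and hence a door, by time $\zeta$. Number the slots so that their last times at a door in $[0,\zeta]$ are $t_1\le\dots\le t_{2m}$. Slot $j$ holds the same card $Z_j$ from time $t_j$ to time $\zeta$. By the chain rule,
$$D_\zeta=\sum_{j=1}^{2m}\delta_j+D(\mu_\zeta\|\Pi_{\mathcal R}\mu_\zeta),\qquad\delta_j:=\log(N-j+1)-H(Z_j\mid Z_1,\dots,Z_{j-1}).$$
By (1.2) and (5.4), the last relative entropy is at most $CM\log M\cdot V_\zeta$.

Fix $j$. Let $I$ be the union of $\mathcal R$ and the door occupied by slot $j$ at time $t_j$. No other slot lies in $I$ at that time. Consider three laws for the cards in the first $j$ slots at time $t_j$:

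* $p$ is their law under $\mu_{t_j}$, which is the law of $(Z_1,\dots,Z_j)$;
* $p'$ is their law under $\Pi_I\mu_{t_j}$;
* $p''$ keeps the law of the first $j-1$ cards, and chooses the last one uniformly among the remaining cards.

Then $\delta_j=D(p\|p'')$ and $p\le Np''$. Taking marginals does not increase Hellinger distance, so (5.4) gives $\|\sqrt p-\sqrt{p'}\|^2\le2V_{t_j}$.

The law $p'$ is obtained from $\mu_{t_j}$ by reading the last card at a uniformly chosen position of $I$. Condition on the first $j-1$ cards, and apply (5.3) to the arrangement of the others. The relative entropy of this arrangement is at most $D_{t_j}\le D_0$ on average. Convexity therefore gives $D(p'\|p'')\le2D_0/M$. By (1.2), the triangle inequality and (1.1),
$$\delta_j\le C\log N\,(V_{t_j}+D_0/M).$$

Let $n_t$ be the number of slots whose last time at a door in $[0,\zeta]$ is $t$. We have shown that
$$D_\zeta1_{\mathcal C}\le C\log m\Big(\frac mMD_0+\sum_{t\ge0}n_tV_t+MV_\zeta\Big).\tag{5.5}$$

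We now remove the conditioning. Suppose that a slot is at a door at time $t$. Let $\eta\ge1$ be the first time with $R_{t+\eta}-R_t\in\{0,L,-L\}$. If this difference is 0, then the slot has met no flipping column, and it is back at its door. By the gambler's ruin formulas, the difference is nonzero with probability at most $1/L$, and $\mathbb E\eta\le CL$. Hence $\mathbb P(t\le\zeta<t+\eta)\le CL/T\le C/L$.

These events are independent of $\mathcal G_t$, and there are $k+1$ doors. Therefore
$$\mathbb E[n_t\mid\mathcal G_t]\le Ck/L.$$
The variable $V_t$ is $\mathcal G_t$-measurable, and $\mathbb EV_\zeta\le T^{-1}\sum_t\mathbb EV_t$. So (5.5) and Lemma 5.4 give
$$\mathbb E[D_\zeta1_{\mathcal C}]\le C\log m\Big(\frac mM+\frac kL+\frac MT\Big)D_0\le Cm^{-1/2}\log m\cdot D_0.$$
For large $k$, this is at most $m^{-2/5}D_0$. ∎

**Proof of Theorem 3.2.** Fix $s\ge1$, and put $T:=sm^2$. Start the walk at the identity, so that $D_0=\log N!\le Cm^{3/2}\log m$. Run four successive rounds, with independent lengths $\zeta_1,\dots,\zeta_4$ distributed as in Lemma 5.5.

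Let $\mathcal C'$ be the event that the rotation covers all residues in each round. Applying Lemma 5.5 conditionally at the start of each round, we get
$$\mathbb E[D_{\zeta_1+\dots+\zeta_4}1_{\mathcal C'}]\le m^{-8/5}D_0\to0.$$
The expected cover time of $\mathbb Z_m$ by $R$ is at most $Cm^2$, and $\mathbb P(\zeta_i<t)\le t/T$. Thus $\mathcal C'$ fails with probability at most $C/s$. By Markov's inequality, $\zeta_1+\dots+\zeta_4$ exceeds $s^2m^2$ with probability at most $4/s$.

By (1.1) and convexity, $d(t)\le\mathbb E\min(1,\sqrt{D_t})$. Since $D_t$ is non-increasing, we obtain
$$\limsup_{k\to\infty}d(s^2m^2)\le C/s.$$
In particular, $t_{\rm mix}\le Cm^2$ for large $k$.

The lower bound in Lemma 5.3 tends to 1 as $s\to0$, so $t_{\rm mix}\ge cm^2$ for large $k$. Lemma 5.2 now gives
$$t_{\rm rel}/t_{\rm mix}\le CL^2/m^2\le C/k^2\to0.$$
Finally, the lower bound in Lemma 5.3 is positive for every $s$. Hence $\liminf d(s\,t_{\rm mix})>0$ for every $s$. For any $\epsilon<1/2$ below this limit, $t_{\rm mix}(\epsilon)\ge s\,t_{\rm mix}\ge s\,t_{\rm mix}(1-\epsilon)$ for large $k$. This rules out pre-cutoff. ∎
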